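# The Hölder singularities of an arbitrary Markov process, and a Borel–Cantelli lemma for capacity

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every càdlàg Markov process in a separable metric space, we determine the Hausdorff dimension of the set of times at which the Hölder exponent is less than $h$, almost surely and for all $h$ at once. The formula involves only the probabilities of leaving a ball in a given time, for the process and its time reversal, evaluated along the path. It holds for every adapted càdlàg process.

The proof rests on two Borel–Cantelli theorems. The first gives the exact capacity and dimension of the limsup of any sequence of pairwise independent random open sets. This solves the dimension problem for random covering sets with arbitrary driving measure and radii. The second shows that an adapted limsup set has the same dimension as its independent counterpart.

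We deduce explicit spectra for processes of variable order on metric spaces, for stable processes run with a dependent multifractal clock, and for ground state-transformed jump processes with an arbitrary positive $L^2$ ground state.

## 1. Introduction and results

Let $X=(X_t)_{t\ge0}$ be a càdlàg process in a separable metric space $(S,d)$, adapted to a complete filtration $(\mathcal F_t)$. For $t\in(0,1)$ put
$$H(t)=\sup\{h\ge0:\ d(X_u,X_t)=O(|u-t|^h)\text{ as }u\to t\}.$$
Define $H^+(t)$ and $H^-(t)$ in the same way with $u\downarrow t$ and $u\uparrow t$, so that $H=\min(H^+,H^-)$.

In $\mathbb R^d$ one also uses the exponent $\widetilde H\ge H$ obtained by subtracting a polynomial. The two agree whenever either is below $1$. We write $\dim$ for Hausdorff dimension and set $\dim\emptyset=\sup\emptyset=0$.

### 1.1 Earlier work

Jaffard [Ja] proved that a Lévy process with no Gaussian part and Blumenthal–Getoor index $\beta>0$ has $\dim\{\widetilde H=h\}=\beta h$ for $h\le1/\beta$; see also [Ba]. The principal extensions are the following.

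* Barral and Seuret [BS1] treated Lévy processes run with an independent multifractal clock satisfying additional ubiquity conditions.
* Barral, Fournier, Jaffard and Seuret [BFJS] treated an increasing Markov process whose index is a Lipschitz, strictly increasing function of position. Its spectrum is random.
* Yang [Ya] treated jump SDEs with Lipschitz, asymptotically stable-like coefficients. He described this as a first step towards the path regularity of general Markov processes. Xu [Xu] treated Boltzmann processes.
* Lőrinczi and Yang [LY] treated ground state transforms of Lévy processes under smoothness assumptions on the ground state. They conjectured that the spectrum changes for rougher ground states.

These proofs use an underlying Poisson process and a ubiquity theorem suited to the model. To my knowledge no general formula was known, even for independent increments.

One obstacle is the *random covering problem*: find the dimension of $\limsup B(x_n,r_n)$ when the $x_n$ are independent with law $\mu$. It was settled for non-singular $\mu$, with much more general shapes, in [FJJS]. For general $\mu$ and $r_n=n^{-\alpha}$, Ekström and Persson [EP] conjectured a formula, which was proved in one range in [JJMS]. Järvenpää, Myllyoja and Seuret [JMS] then showed that in general the conjectured value is only a lower bound, and that the known upper and lower bounds are both optimal. For general radii, no formula in terms of the local dimensions of $\mu$ and the convergence exponent of $(r_n)$ can exist [JJMS].

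### 1.2 The main theorem

Let $\mathcal D_n$ be the set of dyadic intervals $I=[a_I,b_I)\subset[0,1)$ of length $|I|=2^{-n}$, and let $\mathcal D=\bigcup_n\mathcal D_n$. Write $I_n(t)$ for the member of $\mathcal D_n$ containing $t$, and $I^+=[b_I,b_I+|I|]$. Let
$$M^s(B)=\inf\Big\{\sum_i(\operatorname{diam}B_i)^s:\ B\subset\bigcup_i B_i\Big\}$$
be Hausdorff content. A *weight* is a family $w\in[0,1]^{\mathcal D}$. For compact $E\subset[0,1]$ define
$$\Delta_E(w)=\inf\Big\{s>0:\ E\text{ is a countable union of Borel sets }K\text{ with }\sum_{I\in\mathcal D}w_I\,M^s(K\cap I)<\infty\Big\}.$$
This is the first-moment bound, optimised over countable decompositions of $E$.

For $h>0$ consider the conditional exit probabilities
$$p_I(h)=\mathbb P\Big(\sup_{u\in I^+}d(X_u,X_{b_I})>|I|^h\ \Big|\ \mathcal F_{b_I}\Big),$$
$$\hat p_I(h)=\mathbb P\Big(\sup_{a_I-|I|\le u\le a_I}d(X_u,X_{a_I})>|I|^h\ \Big|\ X_u,\ u\ge a_I\Big),$$
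with $\hat p_I(h)=0$ if $a_I=0$.

**Theorem 1.** *Let $E\subset[0,1]$ be compact. Almost surely, for all $h>0$,*
$$\dim\{t\in E:H^+(t)<h\}=\sup_{h'<h}\Delta_E(p(h')),$$
$$\dim\{t\in E:H(t)<h\}=\sup_{h'<h}\max\{\Delta_E(p(h')),\ \Delta_E(\hat p(h'))\},$$
*where $h'$ runs over positive rationals.*

For a time-homogeneous Markov process,
$$p_I(h)=e(X_{b_I},|I|,|I|^h),\qquad\text{where}\quad e(x,t,\rho)=\mathbb P^x\Big(\sup_{u\le t}d(X_u,x)>\rho\Big).$$
The quantity $\hat p_I(h)$ is the corresponding function of $X_{a_I}$ for the reversed process. For a stationary reversible process it equals $e(X_{a_I},|I|,|I|^h)$.

No scaling, regularity, non-degeneracy or correlation assumption is made. Dependence on the path is unavoidable, by [BFJS].

Theorem 1 concerns sublevel sets, that is, the increasing spectrum. It does not describe a decreasing part of the spectrum. Level sets are treated in Theorem 4 under an additional hypothesis.

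### 1.3 Two Borel–Cantelli theorems

For $0<s<d$ let $\|\mu\|^2=\iint|x-y|^{-s}\,d\mu\,d\mu$. The Riesz capacity of a Borel set $B\subset\mathbb R^d$ is
$$C_s(B)=\sup\{\mu(B)^2/\|\mu\|^2:\ \mu\ne0\text{ is a finite measure carried by }B\}.$$

**Theorem 2.** *Let $U_1,U_2,\dots$ be pairwise independent random open subsets of $\mathbb R^d$, let $A=\limsup U_n$, and let $E$ be compact. Let $\mathcal N_s$ be the family of countable unions of Borel sets $K\subset E$ with $\sum_n\mathbb E\,C_s(K\cap U_n)<\infty$. Then for each $s\in(0,d)$, almost surely,*
$$C_s(E\cap A)=\min_{B\in\mathcal N_s}C_s(E\setminus B).$$
*In particular, this capacity vanishes if and only if $E\in\mathcal N_s$. Moreover, almost surely,*
$$\dim(E\cap A)=\inf\Big\{s>0:\ E\text{ is a countable union of Borel sets }K\text{ with }\sum_n\mathbb E\,M^s(K\cap U_n)<\infty\Big\}.$$

For random balls the last series is $\sum_n\int M^s(K\cap B(x,r_n))\,\mu(dx)$. This solves the random covering problem for every $\mu$ and every sequence of radii.

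For a $\{0,1\}$-valued weight $\xi$, put $A(\xi)=\{t:\xi_{I_n(t)}=1\text{ for infinitely many }n\}$.

**Theorem 3.** *Let $\xi$ be a random weight such that $\xi_I$ is $\mathcal F_{b_I+|I|}$-measurable, and let $p_I=\mathbb E[\xi_I\mid\mathcal F_{b_I}]$. For each compact $E\subset[0,1]$, almost surely*
$$\Delta_E(\xi)=\Delta_E(p).$$
*If $\xi$ is $\{0,1\}$-valued, this number equals $\dim(E\cap A(\xi))$.*

The order of conditioning matters: the statement fails if one conditions from coarse scales to fine ones. Take $u\in(\frac12,1)$ and a very rapidly increasing sequence $n_k$. Select $I\in\mathcal D_{n_k}$ with probability $p_I=|I|^u$ if its ancestor in $\mathcal D_{n_{k-1}}$ was selected, and put $p_I=0$ otherwise. With positive probability the limit set has positive dimension. Yet $\Delta_{[0,1]}(p)=0$, as one sees by splitting $[0,1]$ into the limit set and its complementary dyadic intervals and using $\sum p_I\xi_I<\infty$.

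### 1.4 Explicit spectra

For a weight $w$ and $J\in\mathcal D$ put
$$r_w(t)=\liminf_n\frac{-\log_2w_{I_n(t)}}n,\qquad g_J(w)=\limsup_n\frac1n\log_2\Big(1+\sum_{I\in\mathcal D_n,\,I\subset J}w_I\Big).$$

**Theorem 4.** *Let $\beta$ be a càdlàg process with $\inf_{[0,1]}\beta>0$. Suppose that almost surely, for all rational $h>0$:*

* **(U)** *$g_J(p(h))\le h\sup_J\beta$ for all $J\in\mathcal D$;*
* **(L)** *$r_{p(h)}(t)\le1-h\beta_t$ for Lebesgue-almost every $t$ with $h\beta_t<1$.*

*Then almost surely, for all $h\ge0$ and all open $V\subset(0,1)$,*
$$\dim\{t\in V:H(t)=h,\ h\beta_t<1\}=\sup\{h\beta_t:\ t\in V,\ h\beta_t<1\}.$$

**Corollary 5 (variable order).** *Let $X$ be Markov and let $\gamma:S\to(0,\infty)$ be continuous. Suppose that for each $x\in S$ and $\varepsilon>0$ there are a neighbourhood $W$ of $x$ and $c>0$ such that, uniformly in $y\in W$ and $t>0$,*
$$e(y,t,\rho)\le t\rho^{-\gamma(x)-\varepsilon}\quad\text{for all small }\rho,$$
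$$e(y,t,\rho)\ge c\min(1,t\rho^{-\gamma(x)+\varepsilon})\quad\text{along a sequence }\rho\to0.$$
*Then almost surely $H(t)\le1/\gamma(X_t)$ for all $t$, and*
$$\dim\{t\in V:H(t)=h\}=\sup\{h\gamma(X_t):\ t\in V,\ h\gamma(X_t)<1\}$$
*for all open $V\subset(0,1)$ and all $h$, except possibly the countably many $h$ for which $1/h$ is a local minimum value of $t\mapsto\gamma(X_t)$. If $\gamma$ is constant and $V\neq\emptyset$, the dimension is $\gamma h$ for all $h\in[0,1/\gamma]$.*

This is the formula of [BFJS], with no SDE, Lipschitz condition or linear structure.

The hypotheses hold, for example, for pure-jump processes whose kernel is symmetric in $z$ and comparable to $|z|^{-d-\gamma(x)}dz$, with $\gamma:\mathbb R^d\to(0,2)$ merely continuous. The upper bound is Dynkin's formula for a bump function, and the lower bound comes from one jump larger than $2\rho$. They also hold for stable-like processes on fractals, by the heat kernel bounds of [CK].

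**Corollary 6 (dependent clocks).** *Let $Z$ be an isotropic $\alpha$-stable process, $0<\alpha<2$, in some filtration. Let $(\theta_t)$ be a continuous nondecreasing family of finite stopping times with $\theta_1>\theta_0$, and let $X_t=Z_{\theta_t}$. Put $\mu=d\theta$ and*
$$\tau(q)=\liminf_n\frac{-1}n\log_2\sum_{I\in\mathcal D_n}\mu(I)^q,\qquad f(a)=\dim\Big\{t\in(0,1):\lim_{r\to0}\frac{\log\mu(t-r,t+r)}{\log r}=a\Big\}.$$
*The first formula of Theorem 1 holds with $p_I(h)$ replaced by $\min(1,\mu(I^+)|I|^{-\alpha h})$. Moreover, almost surely, for all $h>0$,*
$$\sup_a\,[f(a)-(a-\alpha h)_+]\le\dim\{H<h\}\le\inf_{0<q<1}[q\alpha h-\tau(q)].$$
*Both are equalities if $\tau$ is differentiable on $(0,1)$ and $f(\tau'(q))=q\tau'(q)-\tau(q)$ there.*

For sublevel sets, this gives the increasing part of the spectrum in [BS1] with no independence and no ubiquity condition.

Finally, let $\nu$ be a symmetric Lévy measure on $\mathbb R^d$ with Blumenthal–Getoor index $\beta\in(0,2]$. Let $\varphi>0$ be any Borel function with $\int\varphi^2=1$. The *ground state-transformed process* is the stationary reversible process with invariant law $\pi=\varphi^2dx$ and jump kernel $\varphi(x+z)\varphi(x)^{-1}\nu(dz)$, constructed in §6.3.

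**Corollary 7 (arbitrary ground states).** *For this process, almost surely,*
$$\dim\{H=h\}=\dim\{\widetilde H=h\}=\beta h\qquad\text{for all }h\in[0,1/\beta].$$

The conjecture in [LY, §3.3] is false. For the Kato-class potentials $\mathsf V$ of [LY] this has a direct explanation. The transformed law on $\mathcal F_t$ has density
$$\frac{\varphi(X_t)}{\varphi(X_0)}\exp\Big(-\int_0^t(\mathsf V(X_u)-\lambda_0)\,du\Big)$$
with respect to the Lévy law, where $\lambda_0$ is the ground state energy, so Jaffard's theorem transfers unchanged. Corollary 7 needs neither a potential nor absolute continuity.

## 2. Proof of Theorem 2

Fix $s\in(0,d)$ and write $C=C_s$, $\mathcal N=\mathcal N_s$. Sets of capacity zero are called *polar*. Let $G$ be convolution with $c|x|^{-(d+s)/2}$, normalised so that $\|G\mu\|_{L^2}=\|\mu\|$. We use the following standard facts [AH, Chapters 2 and 5].

* **(C1)** $C$ is countably subadditive and finite on bounded sets. It is continuous along increasing sequences of Borel sets and decreasing sequences of compact sets. Measures of finite energy do not charge polar sets.
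* **(C2)** If $f\in L^2$, then $G|f|<\infty$ off a polar set, and $\int Gf\,d\mu=\langle f,G\mu\rangle$ whenever $\|\mu\|<\infty$. Every function in $C_c^\infty$ has the form $Gf$ with $f\in L^2$.
* **(C3)** For $s'>s$ and Borel $B\subset E$, we have $c_1M^{s'}(B)\le C(B)\le c_2M^s(B)$, with constants independent of $B$.

By a random open set we mean an open set $U$ for which containing a given closed dyadic cube is an event. Let $U^{(m)}$ be the union of the closed dyadic cubes of side $2^{-m}$ contained in $U\cap[-m,m]^d$. It takes finitely many values and increases to $U$. Hence $C(B\cap U)$ is measurable. So is $M^s(B\cap U)$, by the increasing sets lemma [Da].

The family $\mathcal N$ is closed under countable unions and Borel subsets, and contains the polar Borel subsets of $E$.

**Step 1: the convergence half.** If $\sum_n\mathbb E\,C(B\cap U_n)<\infty$, then almost surely
$$C(B\cap A)\le\sum_{n\ge N}C(B\cap U_n)\to0.$$
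So for each $B\in\mathcal N$, almost surely $C(E\cap A)\le C(E\setminus B)$. It remains to find $K$ with $E\setminus K\in\mathcal N$ and $C(E\cap A)\ge C(K)$ almost surely.

**Step 2: a deterministic core.** The construction is modelled on Fuglede's quasi-topology [Fu]. Let $\mathcal W$ be the countable family of finite unions of open balls with rational centres and radii. For real $f\in L^2$ put
$$P(f)=\{x:\ G|f|(x)<\infty,\ Gf(x)>0\}.$$
For each $W\in\mathcal W$ choose a countable dense subset $L_W$ of $\{f\in L^2:E\cap W\cap P(f)\in\mathcal N\}$. Define
$$K=E\setminus\bigcup_{W\in\mathcal W}\ \bigcup_{f\in L_W}\big(W\cap P(f)\big).$$
Then $K$ is Borel and $E\setminus K\in\mathcal N$. We claim that for all $W\in\mathcal W$ and $f\in L^2$,
$$K\cap W\cap P(f)\in\mathcal N\quad\Longrightarrow\quad K\cap W\cap P(f)\text{ is polar}.\tag{1}$$

Indeed, the hypothesis gives $E\cap W\cap P(f)\in\mathcal N$. So there are $f_j\in L_W$ with $\sum_j\|f_j-f\|_2<\infty$. Apply (C2) to $|f|+\sum_j|f_j-f|$. Off a polar set, all $G|f_j|$ are finite and $Gf_j\to Gf$. At such points of $K\cap W$ we have $Gf_j\le0$ by the definition of $K$, and hence $Gf\le0$. This proves (1).

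**Step 3: every measure on the core can be approximated.** Put $O_N=\bigcup_{n\ge N}U_n$. We show that almost surely
$$C(K\cap W\cap O_N)=C(K\cap W)\qquad\text{for all }W\in\mathcal W,\ N\ge1.\tag{2}$$

Fix $W$, $N$, $\varepsilon>0$ and a probability measure $\mu$ of finite energy carried by $K\cap W$. Call a finite family of random measures $(\mu_n)_{N\le n\le N'}$ *admissible* if:

* each $\mu_n$ is a function of $U_n$ taking finitely many values;
* each $\mu_n$ is carried by $K\cap W\cap U_n$;
* $\sum_n\mathbb E\|\mu_n\|^2\le\varepsilon$.

The vectors $\sum_n\mathbb E\,G\mu_n$ arising from admissible families form a convex set $\mathcal C\subset L^2$ containing $0$. We claim that $G\mu\in\overline{\mathcal C}$.

If not, the Hahn–Banach theorem gives $f\in L^2$ with
$$0\le\sup_{v\in\mathcal C}\langle f,v\rangle<\int Gf\,d\mu<\infty.\tag{3}$$
For $\delta>0$ let $B_\delta=K\cap W\cap P(f)\cap\{Gf>\delta\}$.

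Any nonzero measure of finite energy can be rescaled so that its mass equals its energy. The common value is then the ratio in the definition of capacity. Using $U_n^{(m)}$ with $m=m(n)$ large, we can therefore choose measures $\gamma_n$, each a function of $U_n$ with finitely many values and carried by $B_\delta\cap U_n$, such that
$$\|\gamma_n\|^2=\gamma_n(\mathbb R^d),\qquad c_n:=\mathbb E\,\gamma_n(\mathbb R^d)\ge\tfrac12\,\mathbb E\,C(B_\delta\cap U_n).$$
If $\ell=\sum_{n=N}^{N'}c_n>0$, the family $\mu_n=(\varepsilon/\ell)^{1/2}\gamma_n$ is admissible, and
$$\Big\langle f,\sum_n\mathbb E\,G\mu_n\Big\rangle=\sum_n\mathbb E\int Gf\,d\mu_n\ge\delta(\varepsilon\ell)^{1/2}.$$
By (3), $\ell$ stays bounded as $N'\to\infty$. So $B_\delta\in\mathcal N$ for every $\delta>0$, and therefore $K\cap W\cap P(f)\in\mathcal N$. By (1) this set is polar, so $\int Gf\,d\mu\le0$. This contradicts (3) and proves the claim.

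Choose an admissible family with $\|G\mu-\sum\mathbb E\,G\mu_n\|_2^2\le\varepsilon$. By pairwise independence,
$$\mathbb E\Big\|G\mu-\sum_nG\mu_n\Big\|_2^2\le\varepsilon+\sum_n\mathbb E\|\mu_n\|^2\le2\varepsilon.$$
Taking $\varepsilon=2^{-j}$, we obtain random measures $\lambda_j$ carried by $K\cap W\cap O_N$ with $G\lambda_j\to G\mu$ in $L^2$ almost surely. Then $\|\lambda_j\|\to\|\mu\|$. Also $\lambda_j(E)\to1$, by (C2) applied to a test function equal to $1$ on $E$.

Hence $C(K\cap W\cap O_N)\ge\|\mu\|^{-2}$ almost surely. Letting $\mu$ run through a maximising sequence proves (2).

**Step 4: a Baire argument.** Fix an outcome satisfying (2), and let $a<C(K)$. Choose $W_0\in\mathcal W$ containing $E$.

Suppose that $C(K\cap W_{N-1})>a$. The open set $W_{N-1}\cap O_N$ is an increasing union of members of $\mathcal W$ whose closures it contains. By (2) and (C1) there is $W_N\in\mathcal W$ with
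$$\overline{W_N}\subset W_{N-1}\cap O_N,\qquad C(K\cap W_N)>a.$$
The compact sets $E\cap\overline{W_N}$ decrease to a subset of $E\cap A$, which has capacity at least $a$ by (C1). So $C(E\cap A)\ge C(K)$, and the capacity formula follows. If the minimum is $0$, then $K$ is polar and $E\in\mathcal N$.

**Step 5: dimension.** Let $s_0\le d$ be the infimum in the theorem. Step 1 with $M^s$ in place of $C$ gives $\dim(E\cap A)\le s_0$. If $0<s<s_0$, then $E\notin\mathcal N_s$ by (C3). So almost surely $C_s(E\cap A)>0$, and $\dim(E\cap A)\ge s$. ∎

## 3. Proof of Theorem 3

For a deterministic weight $w$, let $A^*_w=A(\eta)$, where the $\eta_I$ are independent Bernoulli variables with means $w_I$. Theorem 2, applied to the interiors of the selected intervals, gives
$$\dim(E\cap A^*_w)=\Delta_E(w)\quad\text{almost surely}.\tag{4}$$
Taking $w$ to be $\{0,1\}$-valued proves the last assertion of Theorem 3.

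Write $w^\varepsilon_I=|I|^\varepsilon w_I$.

**Lemma 8.**

*(a) $\Delta_E(w^\varepsilon)\le\Delta_E(w)\le\Delta_E(w^\varepsilon)+\varepsilon$.*

*(b) If $\sum_Iw_IM^s(K\cap I)<\infty$ and $u>0$, then $M^{s+u}(K\cap\{r_w<u\})=0$. Consequently $\Delta_E(w)\ge\dim(E\cap\{r_w\le u\})-u$ for all $u\ge0$.*

*Proof.* Sets covering $K\cap I$ may be taken inside $I$, so $M^{s+u}(K\cap I)\le|I|^uM^s(K\cap I)$. This gives (a).

It also shows that the sum of $M^{s+u}(K\cap I)$ over the intervals with $w_I\ge|I|^u$ converges. Each point with $r_w<u$ lies in infinitely many of these intervals, which gives (b). ∎

From now on we identify points of $[0,1]$ with binary sequences. This is a bijection off a countable set and preserves dimension. In this section and in the lower bound of §5, topological terms refer to $\{0,1\}^{\mathbb N}$, in which every $I\in\mathcal D$ is compact and open.

### 3.1 Thick sets

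Call a closed set $F$ *$w$-thick* if
$$\sum_{I\subset J,\ I\cap F\ne\emptyset}w_I=\infty\qquad\text{for every }J\in\mathcal D\text{ that meets }F.$$
The closure of any union of thick sets is thick. So every closed set $\Gamma$ has a largest $w$-thick subset $\kappa_w(\Gamma)$, possibly empty. Intersecting a thick set with $J\in\mathcal D$ preserves thickness, so
$$\kappa_w(\Gamma)\cap J=\kappa_w(\Gamma\cap J).\tag{5}$$

The set of pairs $(w,\Gamma)$ with $\kappa_w(\Gamma)\neq\emptyset$ is the projection of a Borel set of triples $(w,\Gamma,F)$. It is therefore analytic, and so universally measurable. The same holds for the hitting events below.

The next lemma is a dyadic version of the hitting criterion of [JMS].

**Lemma 9.** *A closed set $\Gamma$ meets $A^*_w$ with probability $1$ if $\kappa_w(\Gamma)\ne\emptyset$, and with probability $0$ otherwise.*

*Proof.* Let $F\subset\Gamma$ be nonempty and thick. By the second Borel–Cantelli lemma, almost surely for every $N$ the selected intervals of generation at least $N$ cover a dense open subset of $F$. Baire's theorem gives $F\cap A^*_w\ne\emptyset$.

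Conversely, remove from $\Gamma$ every $J$ such that $\Gamma\cap J\cap A_w^*=\emptyset$ almost surely. Call the remaining closed set $F$. Almost surely $\Gamma\cap A^*_w\subset F$. If $J$ meets $F$, then $F\cap J$ meets $A^*_w$ with positive probability. By the first Borel–Cantelli lemma, the series for $F$ and $J$ diverges. So $F$ is thick, and it is nonempty if $\Gamma$ is hit with positive probability. ∎

### 3.2 The largest thick subset is adapted

Let $\xi$ and $p$ be as in Theorem 3.

**Lemma 10.** *Let $\chi_I\in\{0,1\}$ be $\mathcal F_{b_I}$-measurable. Put $S_n=\sum_{I\in\mathcal D_n}\chi_I\xi_I$ and $T_n=\sum_{I\in\mathcal D_n}\chi_Ip_I$. Almost surely, for all large $n$,*
$$S_n\le2T_n+n,\qquad T_n\le2S_n+2n.$$
*In particular $g_J(\xi)=g_J(p)$ almost surely.*

*Proof.* On $[0,1]$ we have $e^x\le1+2x$ and $e^{-x}\le1-x/2$. Conditioning successively at the times $k2^{-n}$ gives $\mathbb E\,e^{S_n-2T_n}\le1$ and $\mathbb E\,e^{T_n/2-S_n}\le1$. So each of the two inequalities fails with probability at most $e^{-n}$. ∎

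**Lemma 11.** *For each deterministic closed $\Gamma$ and each $\varepsilon>0$, almost surely $\kappa_{\xi^\varepsilon}(\Gamma)=\kappa_{p^\varepsilon}(\Gamma)$.*

*Proof.* Let $F$ be either of the two sets. We first show that
$$\{F\cap I\ne\emptyset\}\in\mathcal F_{b_I}\qquad\text{for all }I\in\mathcal D.\tag{6}$$

By (5), this event depends only on the weights of the intervals $I'\subset I$. There is at most one such interval per generation with $b_{I'}=b_I$. Their total weight is at most $\sum_n2^{-\varepsilon n}<\infty$, so they can be given weight zero without affecting thickness.

Every other $I'\subset I$ has $b_{I'}+|I'|\le b_I$, so $\xi_{I'}$ and $p_{I'}$ are $\mathcal F_{b_I}$-measurable. Universal measurability and completeness of the filtration give (6).

For each $J$, apply Lemma 10 with $\chi_I=\mathbf 1\{I\subset J,\ I\cap F\ne\emptyset\}$. Almost surely, the series $\sum2^{-\varepsilon n}S_n$ and $\sum2^{-\varepsilon n}T_n$ converge or diverge together. So $F$ is thick for both weights. By maximality, each of the two sets contains the other. ∎

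### 3.3 Testing with percolation

We use Hawkes's method [Ha, Ly], which was applied to limsup sets in [KPX].

For $J\in\mathcal D$ and $0<s<1$, retain each dyadic $I\subsetneq J$ independently with probability $2^{-s}$. Let $\Gamma_s^J$ be the closed set of points of $J$ that lie in no discarded interval. Write $Q$ for this auxiliary probability. For Borel $B\subset J$,
$$Q(\Gamma^J_s\cap B\ne\emptyset)=0\ \text{ if }\dim B<s,\qquad Q(\Gamma^J_s\cap B\ne\emptyset)\ge|J|^{-s}C_s(B).\tag{7}$$
These are the usual first and second moment bounds. An interval $I$ survives with probability $(|I|/|J|)^s$. The probability that $x$ and $y$ both survive to a given generation, divided by the product of their individual probabilities, is at most $(|J|/|x-y|)^s$.

Put
$$q_s^J(w,E)=Q\big(\kappa_w(\Gamma^J_s\cap E)\ne\emptyset\big).$$
By Lemma 9 and Fubini's theorem, this is the probability that $\Gamma_s^J$ meets $E\cap A^*_w$. By (4) and (7), for $J=[0,1)$ it is positive if $s<\Delta_E(w)$ and zero if $s>\Delta_E(w)$.

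By Lemma 11 and Fubini's theorem, almost surely
$$q^J_s(\xi^\varepsilon,E)=q^J_s(p^\varepsilon,E)\qquad\text{for all }J\in\mathcal D\text{ and all rational }s\in(0,1),\ \varepsilon>0.\tag{8}$$
Hence $\Delta_E(\xi^\varepsilon)=\Delta_E(p^\varepsilon)$. Letting $\varepsilon\to0$ and using Lemma 8(a) proves Theorem 3. ∎

For Theorem 4 we need a quantitative consequence.

**Lemma 12.** *Suppose that $\xi$ is $\{0,1\}$-valued. Almost surely, for all rational $s\in(0,1)$ and all $J\in\mathcal D$ with $\operatorname{ess\,sup}_Jr_p<1-s$,*
$$Q(\Gamma_s^J\cap A(\xi)\ne\emptyset)\ge(1-s)/2.$$

*Proof.* Fix an outcome satisfying (8) with $E=[0,1]$. Choose a rational $\varepsilon>0$ and $u<1-s$ such that $r_{p^\varepsilon}=r_p+\varepsilon<u$ almost everywhere on $J$.

Apply Theorem 2 on $\bar J$ to the independent model with weight $p^\varepsilon$. By (C3) with $s'=1-u$ and Lemma 8(b), every set in $\mathcal N_s$ is Lebesgue-null. Testing capacity with Lebesgue measure on $J$ gives
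$$C_s(J\cap A^*_{p^\varepsilon})\ge\tfrac12(1-s)(2-s)|J|^s.$$
By (7) and (8), $q^J_s(\xi^\varepsilon,[0,1])\ge(1-s)/2$. A nonempty $\xi^\varepsilon$-thick set meets $A(\xi)$, by Baire's theorem. ∎

## 4. Proof of Theorem 1

Let $\xi_I(h)$ be the indicator of the event defining $p_I(h)$, and write $A_h=A(\xi(h))$. We claim that
$$\{H^+<h\}\subset A_h\subset\{H^+\le h\}.\tag{9}$$
The second inclusion holds because $I_n(t)^+\subset[t,t+2^{1-n}]$.

For the first, let $b_n$ be the right endpoint of $I_n(t)$. Then $b_n\downarrow t$ and $b_{n-1}\in\{b_n,b_n+2^{-n}\}$. So the intervals $I_n(t)^+$, $n\ge N$, form a chain covering $(t,t+2^{-N}]$. If $t\notin A_h$, right continuity gives, for all large $N$,
$$\sup_{t\le u\le t+2^{-N}}d(X_u,X_t)\le\sum_{n\ge N}2^{-nh}.$$
Thus $H^+(t)\ge h$, which proves (9).

By (9), $\{H^+<h\}$ is the union of the sets $A_{h'}$ over rational $h'<h$. Theorem 3 gives the first formula.

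Now reflect time by $t\mapsto1-t$ and use the backward filtration. The analogue of (9) for $H^-$ holds at all non-dyadic continuity times, hence off a countable set. Theorem 3 gives the formula for $H^-$ in terms of $\hat p$. Finally, $\{H<h\}=\{H^+<h\}\cup\{H^-<h\}$. ∎

The same chaining gives a two-sided upper bound that involves only $p$. If $t$ is a continuity time and $H(t)<h$, then for infinitely many $n$ we have $\xi_I(h)=1$ either for $I=I_n(t)$ or for the interval two places to its left. Cover such times by the fivefold enlargements of the selected intervals, and apply Lemma 10. Almost surely,
$$\dim(J\cap\{H<h\})\le g_J(\xi(h))=g_J(p(h))\qquad\text{for all }J\in\mathcal D\text{ and rational }h>0.\tag{10}$$

## 5. Proof of Theorem 4

Fix an outcome for which (U), (L), (10) and Lemma 12 for $\xi(h')$ hold for all rational $h'>0$. No further exceptional set depends on $h$. Let $D$ be the countable set of dyadic points and discontinuities of $\beta$.

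**Upper bound.** By (10) and (U),
$$\dim(J\cap\{H\le h\})\le h\sup_J\beta\qquad\text{for all }J\in\mathcal D,\ h\ge0.\tag{11}$$
For any $\eta>0$, each $t\notin D$ lies in some $J$ with $\sup_J\beta<\beta_t+\eta$. Countable stability of dimension gives the upper bound, even with $H(t)\le h$ in place of $H(t)=h$.

**Lower bound.** We use a percolation with variable exponent. It plays the role of the localised ubiquity theorem [BS2] in earlier work.

We may assume that $h>0$. Let $t_0\in V$ satisfy $h\beta_{t_0}<1$, and let $0<s_0<h\beta_{t_0}$. By right continuity there is a dyadic $J_0\subset V$ with
$$s_0\le h\inf_{J_0}\beta\le h\sup_{J_0}\beta<1.$$
Let $\Gamma\subset J_0$ be the percolation set in which $I$ is retained with probability $2^{-\sigma_I}$, where $\sigma_I=h\sup_I\beta$. It is nonempty with positive probability. It is stochastically contained in $\Gamma^{J_0}_{s_0}$, so almost surely it misses $D$.

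*(i) $Q$-almost surely, $\Gamma$ misses $\{H<h\}$.*

Fix a rational $h'<h$. Each point of $J_0\setminus D$ lies in some $J\subset J_0$ with $h'\sup_J\beta<h\inf_J\beta=:s$. The set $\Gamma\cap J$ is stochastically contained in $\Gamma_s^J$. By (11) and (7), it misses $\{H\le h'\}$.

*(ii) For each rational $h'>h$ with $h'\sup_{J_0}\beta<1$, the set $A_{h'}\cap\Gamma$ is $Q$-almost surely dense in $\Gamma$.*

Call $J\subset J_0$ *good* if $\sigma_J<h'\inf_J\beta$. For such $J$, choose a rational $s$ strictly between these two numbers. By (L), $\operatorname{ess\,sup}_Jr_{p(h')}<1-s$.

Given that $J$ and its ancestors are retained, $\Gamma\cap J$ stochastically contains $\Gamma^J_s$. By Lemma 12, it meets $A_{h'}$ with probability at least $c=(1-h'\sup_{J_0}\beta)/2>0$.

Fix a dyadic $J_1\subset J_0$, and let $Z$ be the event that $\Gamma\cap J_1$ meets $A_{h'}$. For $t\in J_0\setminus D$, the interval $I_m(t)$ is good for all large $m$. So on $\{\Gamma\cap J_1\ne\emptyset\}$, the conditional probability of $Z$ given the first $m$ generations is at least $c$ for all large $m$. By Lévy's zero–one law, $Z$ occurs almost surely on that event. This proves (ii).

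The sets $A_{h'}$ are $G_\delta$. By (ii) and Baire's theorem, almost surely on $\{\Gamma\neq\emptyset\}$ there is a point of $\Gamma$ lying in all of them. By (9) and (i), this point has $H=h$.

Hence $\Gamma^{J_0}_{s_0}$ meets $\{H=h\}$ with positive probability. By (7), $\dim(J_0\cap\{H=h\})\ge s_0$. ∎

**Remark 13.** Suppose that $S=\mathbb R^d$, and that (L) holds for the conditional probabilities of the smaller events
$$\{X\text{ has a jump larger than }2|I|^h\text{ in }(b_I,b_I+|I|]\}.$$
Then Theorem 4 also holds for $\widetilde H$.

To see this, use these events in (ii). Subtracting a polynomial does not change jumps, so the points obtained satisfy $\widetilde H\le h$, as in [Ja, Lemma 1]. They also satisfy $\widetilde H\ge H\ge h$. The upper bound follows from $\{\widetilde H=h\}\subset\{H\le h\}$.

## 6. Proofs of the corollaries

### 6.1 Variable order

Put $\beta_t=\gamma(X_t)$. The closure of $X(J)$ is compact, so it is covered by finitely many of the neighbourhoods $W$. Thus for large $n$,
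$$p_I(h)\le|I|^{1-h(\sup_J\beta+\varepsilon)}$$
for all $I\in\mathcal D_n$ inside $J$, except possibly the last one. This gives (U).

For (L), fix $t$ and take $x=X_t$. For $\rho$ in the given sequence, choose $n$ with $2^{-nh}\le\rho<2^{-(n-1)h}$. By right continuity, $X_{b_{I_n(t)}}\in W$ when $n$ is large. Hence
$$p_{I_n(t)}(h)\ge c'\min\big(1,\,2^{-n+nh(\beta_t-\varepsilon)}\big)$$
for infinitely many $n$. This gives (L).

Next we show that $H\le1/\beta$ everywhere. Fix $x$ and $\varepsilon<\gamma(x)$. Take $W$ open and so small that $\gamma<\gamma(x)+\varepsilon$ on $W$. For $\rho$ in the sequence put $\delta=\rho^{\gamma(x)-\varepsilon}$ and $m=\lceil\log^2\rho\rceil$.

Call $k$ *quiet* if $X_{k\delta}\in W$ and $X$ stays within distance $\rho$ of $X_{k\delta}$ during $[k\delta,(k+1)\delta]$. By the Markov property, the probability of a run of $m$ quiet indices starting at some $k\le1+1/\delta$ is at most $(2+1/\delta)(1-c)^m$. This tends to $0$.

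So almost surely there are arbitrarily small $\rho$ with no such run. Whenever $X_t\in W$, it follows that $X([t,t+(m+1)\delta])$ has diameter greater than $\rho$ for arbitrarily small $\rho$. Thus $H(t)\le1/(\gamma(x)-\varepsilon)$. Cover $S$ by countably many such $W$, and let $\varepsilon\to0$.

It remains to consider times with $H(t)=h$ and $h\beta_t=1$, which Theorem 4 omits. Such a $t$ is a continuity time of $X$, and hence of $\beta$. If $t\in V$ is not a local minimum of $\beta$, then the supremum in Theorem 4 already equals $1$, so the omitted times do not change the dimension. Any real function on an interval has only countably many local minimum values.

If $\gamma$ is constant, then $\{H<1/\gamma\}$ is Lebesgue-null by (11). So $H=1/\gamma$ almost everywhere. ∎

### 6.2 Dependent clocks

Start $Z$ at $0$. We first check that for every finite stopping time $T$ and every $\rho>0$,
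$$\mathbb P\Big(\sup_{u\le T}|Z_u|>\rho\Big)\asymp\mathbb E\min(1,T\rho^{-\alpha}),\tag{12}$$
with constants depending only on the law of $Z$.

Dynkin's formula for a rescaled bump function bounds the left side by $\mathbb P(T>\rho^\alpha)+C\rho^{-\alpha}\mathbb E[T\wedge\rho^\alpha]$. This gives the upper bound.

For the lower bound, let $\sigma$ be the time of the first jump larger than $2\rho$. Its rate is $\lambda=c\rho^{-\alpha}$, so $\mathbb P(\sigma\le T)=\lambda\,\mathbb E[T\wedge\sigma]$. Since $\min(1,\lambda T)\le\mathbf 1_{\{\sigma\le T\}}+\lambda(T\wedge\sigma)$, we get $\mathbb E\min(1,\lambda T)\le2\,\mathbb P(\sigma\le T)$. This proves (12).

Let $(\mathcal F_t)$ be the time-changed filtration, and let $w_I=\min(1,\mu(I^+)|I|^{-\alpha h})$. Applying (12) conditionally at time $\theta_{b_I}$ gives $p_I(h)\asymp\mathbb E[w_I\mid\mathcal F_{b_I}]$. By Theorem 3 and Lemma 10, almost surely for all rational $h$,
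$$\Delta_E(p(h))=\Delta_E(w),\qquad g_J(p(h))=g_J(w).$$
This proves the first assertion. The upper bound follows from (10), the inequality $\min(1,x)\le x^q$, and $\tau\le0$ on $(0,1)$.

For the lower bound, fix $a$ and $\varepsilon>0$. The set defining $f(a)$ is contained in the union of the sets
$$L_k=\{t:\ \mu(t-r,t+r)\ge r^{a+\varepsilon}\text{ for all }r<1/k\}.$$
All but countably many $t\in L_k$ are limits of points $t+r\in L_k$ with $r\downarrow0$. For these $r$ we have $\mu(t,t+2r)\ge r^{a+\varepsilon}$. The intervals $I_n(t)^+$, $n\ge N$, cover $(t,t+2^{-N}]$, so $r_w(t)\le(a+\varepsilon-\alpha h)_+$. Lemma 8(b) and Theorem 1 give the lower bound.

For the last assertion take $a=\tau'(q)$. If $\tau'(q)=\alpha h$ for some $q$, the two bounds coincide. Otherwise let $q\to1$ if $\tau'>\alpha h$ throughout, and $q\to0$ if $\tau'<\alpha h$ throughout. The two bracketed expressions then differ by $(1-q)|\tau'(q)-\alpha h|$ or $q|\tau'(q)-\alpha h|$ respectively. This tends to $0$ because $\tau$ is concave. ∎

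### 6.3 Arbitrary ground states

**Construction.** On $L^2(\pi)$ consider the form
$$\mathcal E(f)=\tfrac12\iint|f(x+z)-f(x)|^2\,\varphi(x)\varphi(x+z)\,dx\,\nu(dz).$$
By Cauchy–Schwarz,
$$\int\varphi(x)\varphi(x+z)\,dx\le1.\tag{13}$$
So $\mathcal E$ is finite on $C^1_c$. It is closable there, and its closure is a regular Dirichlet form [FOT, Example 1.2.4].

By cutting off, the domain contains every bounded $C^1$ function with bounded gradient. In particular it contains $1$, and $\mathcal E(1)=0$. So the associated Hunt process is conservative, and its jump kernel is $\varphi(x+z)\varphi(x)^{-1}\nu(dz)$ [FOT, §§5.3, 7.2]. We start it from $\pi$.

**Condition (U).** For continuous $f$ in the domain, the Lyons–Zheng argument [LZ] gives
$$\mathbb E\sup_{u\le t}|f(X_u)-f(X_0)|^2\le Ct\,\mathcal E(f).\tag{14}$$
Indeed, for $f$ in the domain of the generator,
$$2\big(f(X_u)-f(X_0)\big)=N_u-(\hat N_t-\hat N_{t-u}),$$
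where $N$ and $\hat N$ are the Dynkin martingales of the process and of its reversal at time $t$. Both have variance $2t\,\mathcal E(f)$ at time $t$. Doob's inequality proves (14) over any finite set of times. Density and right continuity give the general case.

Apply (14) to $f(x)=e^{i\zeta\cdot x/\rho}$ and average over a standard Gaussian vector $\zeta$. The average of $|f(x)-f(y)|^2$ is comparable to $1\wedge(|x-y|^2/\rho^2)$. Using (13), for $\rho\le1$,
$$\int e(x,t,\rho)\,\pi(dx)\le Ct\int\Big(1\wedge\frac{|z|^2}{\rho^2}\Big)\nu(dz)\le C_\varepsilon\,t\rho^{-\beta-\varepsilon}.$$
So $\mathbb E\sum_{I\in\mathcal D_n}p_I(h)\le C_\varepsilon2^{nh(\beta+\varepsilon)}$. Markov's inequality and the Borel–Cantelli lemma give (U) with $\beta_t\equiv\beta$.

**Condition (L).** Let $\sigma$ be the time of the first jump larger than $2\rho$, and put
$$\lambda=\nu(|z|>2\rho),\qquad k(x)=\frac1{\lambda\varphi(x)}\int_{|z|>2\rho}\varphi(x+z)\,\nu(dz).$$
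Translation is continuous in $L^2$, and $\nu$ has infinite mass near $0$. Hence
$$\delta_\rho:=\|k-1\|_{L^2(\pi)}\le\frac1\lambda\int_{|z|>2\rho}\|\varphi(\cdot+z)-\varphi\|_2\,\nu(dz)\longrightarrow0\qquad(\rho\to0).$$
The compensation formula gives, for $\pi$-almost every $x$,
$$\mathbb P^x(\sigma\le t)=\lambda\,\mathbb E^x\int_0^tk(X_u)\mathbf 1_{\{u<\sigma\}}\,du.\tag{15}$$
By (13), $\mathbb P(\sigma\le t)\le\lambda t$. For $u\le t$ we also have
$$1-k(X_u)\mathbf 1_{\{u<\sigma\}}\le|1-k(X_u)|+\mathbf 1_{\{\sigma\le t\}}.$$
So (15), stationarity and Markov's inequality yield
$$\pi\{x:\ \mathbb P^x(\sigma\le t)<\lambda t/2\}\le2(\delta_\rho+\lambda t).\tag{16}$$

Take $t=2^{-n}$ and $\rho=2^{-nh}$, and write $\lambda=\lambda_n$. By the definition of the index, $\limsup_nn^{-1}\log_2\lambda_n=h\beta$. If $h\beta<1$, the right side of (16) tends to $0$.

Pass to a subsequence attaining the limsup. By stationarity, (L) for the jump events holds almost surely at each fixed time. By Fubini's theorem, it holds almost surely at almost every time. Theorem 4 and Remark 13 prove the corollary for $h<1/\beta$.

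**The endpoint.** By (15), $1\ge\lambda t\,(\mathbb P(\sigma>t)-\delta_\rho)$. If $h\beta>1$, then $\lambda_n2^{-n}\to\infty$ along a subsequence, so $\mathbb P(\sigma>2^{-n})\to0$ along it.

Hence $\widetilde H\le1/\beta$ almost surely at each fixed time, and so almost surely at almost every time. Also $\{H<1/\beta\}$ is Lebesgue-null by (11). Thus $H=\widetilde H=1/\beta$ almost everywhere, and both level sets at $h=1/\beta$ have dimension $1$. ∎

## References

[AH] D. R. Adams, L. I. Hedberg, *Function Spaces and Potential Theory*, Springer, 1996.

[Ba] P. Balança, Fine regularity of Lévy processes and linear (multi)fractional stable motion, *Electron. J. Probab.* 19 (2014), no. 101.

[BFJS] J. Barral, N. Fournier, S. Jaffard, S. Seuret, A pure jump Markov process with a random singularity spectrum, *Ann. Probab.* 38 (2010), 1924–1946.

[BS1] J. Barral, S. Seuret, The singularity spectrum of Lévy processes in multifractal time, *Adv. Math.* 214 (2007), 437–468.

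[BS2] J. Barral, S. Seuret, A localized Jarník–Besicovitch theorem, *Adv. Math.* 226 (2011).

[CK] Z.-Q. Chen, T. Kumagai, Heat kernel estimates for stable-like processes on $d$-sets, *Stochastic Process. Appl.* 108 (2003).

[Da] R. O. Davies, Increasing sequences of sets and Hausdorff measure, *Proc. London Math. Soc.* 20 (1970).

[EP] F. Ekström, T. Persson, Hausdorff dimension of random limsup sets, *J. London Math. Soc.* 98 (2018).

[FJJS] D.-J. Feng, E. Järvenpää, M. Järvenpää, V. Suomala, Dimensions of random covering sets in Riemann manifolds, *Ann. Probab.* 46 (2018).

[FOT] M. Fukushima, Y. Oshima, M. Takeda, *Dirichlet Forms and Symmetric Markov Processes*, 2nd ed., de Gruyter, 2011.

[Fu] B. Fuglede, The quasi topology associated with a countably subadditive set function, *Ann. Inst. Fourier* 21 (1971).

[Ha] J. Hawkes, Trees generated by a simple branching process, *J. London Math. Soc.* 24 (1981).

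[Ja] S. Jaffard, The multifractal nature of Lévy processes, *Probab. Theory Related Fields* 114 (1999), 207–227.

[JJMS] E. Järvenpää, M. Järvenpää, M. Myllyoja, Ö. Stenflo, Ekström–Persson conjecture regarding random covering sets, arXiv:2402.18289.

[JMS] E. Järvenpää, M. Myllyoja, S. Seuret, Hitting probabilities and the Ekström–Persson conjecture, arXiv:2506.10448.

[KPX] D. Khoshnevisan, Y. Peres, Y. Xiao, Limsup random fractals, *Electron. J. Probab.* 5 (2000).

[LY] J. Lőrinczi, X. Yang, Multifractal properties of sample paths of ground state-transformed jump processes, arXiv:1705.00551.

[Ly] R. Lyons, Random walks and percolation on trees, *Ann. Probab.* 18 (1990).

[LZ] T. Lyons, W. Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result, *Astérisque* 157–158 (1988).

[Xu] L. Xu, The multifractal nature of Boltzmann processes, *Stochastic Process. Appl.* 126 (2016).

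[Ya] X. Yang, Multifractality of jump diffusion processes, *Ann. Inst. H. Poincaré Probab. Statist.* 54 (2018); arXiv:1502.03938.
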